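\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{thm}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem*{lem}{Lemma}
\newtheorem*{cor}{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\GG}{\mathbf G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fn}{\mathfrak n}
\newcommand{\hf}{\tfrac12}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Ad}{Ad}

\title{The local Gross--Prasad conjecture for special orthogonal groups: normalized periods for arbitrary parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section*{Introduction}

Throughout, $F$ is a $p$-adic field whose residue field has $q$ elements, and groups are identified with their $F$-points. Consider two non-degenerate quadratic spaces $V$, $V'$ over $F$, where $V$ is the orthogonal sum of $V'$, a line and some hyperbolic planes. Put $G=SO(V)$, $G'=SO(V')$ and $\GG=G\times G'$. The Bessel subgroup $H\subset\GG$ and its character $\xi$ are recalled in 1.2. If $\dim V=\dim V'+1$, then $H$ is the diagonal copy of $G'$ and $\xi=1$. For an irreducible representation $\Sigma=\sigma\boxtimes\sigma'$ of $\GG$, the multiplicity $m(\sigma,\sigma')=\dim\Hom_H(\Sigma,\xi)$ is at most $1$ ([AGRS], [W4], [GGP1]).

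We use the parametrization of [W1] and [MW]. Write $\nu=|\det|_F$, and identify representations of linear groups with their parameters. A parameter of $G$ has the form
$$\varphi=\varphi_0\oplus\bigoplus_{j=1}^t(\tau_j\nu^{b_j}\oplus\check\tau_j\nu^{-b_j}),\qquad b_1>\dots>b_t>0,$$
with $\varphi_0$ and the $\tau_j$ tempered. Its packet $\Pi^G(\varphi)$ consists of the Langlands quotients $\sigma(\varphi,\epsilon)$ of $\tau_1\nu^{b_1}\times\dots\times\tau_t\nu^{b_t}\rtimes\sigma(\varphi_0,\epsilon)$, where $\epsilon$ is a character of the component group of $\varphi_0$. The same notation with primes is used for $G'$. Gross and Prasad attach to $(\varphi,\varphi')$ a sign $E(\varphi,\varphi')$ and two characters $\boldsymbol\epsilon$, $\boldsymbol\epsilon'$, which depend only on $(\varphi_0,\varphi'_0)$. Put $\mu(G,G')=1$ if $\GG$ is quasi-split and $\mu(G,G')=-1$ otherwise.

Moeglin and Waldspurger [MW] proved that if $\varphi$ and $\varphi'$ are \emph{generic}, then the above induced representations are irreducible, and $m(\sigma,\sigma')=1$ exactly when $E(\varphi,\varphi')=\mu(G,G')$ and $(\sigma,\sigma')=(\sigma(\varphi,\boldsymbol\epsilon),\sigma'(\varphi',\boldsymbol\epsilon'))$. The tempered case is due to Waldspurger [W1]. Without genericity this statement about $m$ is false. For parameters of Arthur type, Gan, Gross and Prasad proposed a substitute [GGP2], and Chen, Chong and Wang [CCW] proved its existence part.

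In the tempered case more is known: the invariant form is given by an explicit integral
$$\cL(v,\check v)=\int_H\langle\Sigma(h)v,\check v\rangle\,\xi(h)^{-1}\,dh,$$
which is positive and is non-zero exactly when $m(\sigma,\sigma')=1$ ([II], [W2]). Multiplied by $L(1,\Ad)/L(\hf,\varphi\otimes\varphi')$, it is, up to a positive constant, the local factor in the conjectures of Ichino--Ikeda [II] and Liu [Li]. For non-tempered $\Sigma$ the integral may diverge and both $L$-factors may be infinite. Ichino and Ikeda conjectured that the normalized integral can nevertheless be continued analytically, and that it then defines an invariant form on $\Sigma\otimes\check\Sigma$ whenever $m(\sigma,\sigma')=1$ ([II], Conjecture 3.1). We prove a precise form of this. We also show that, when stated for this period, the Gross--Prasad rule holds for \emph{all} parameters.

Let $\Sigma$ be the Langlands quotient of $\Ind_P^{\GG}(\tau_b)$. Here $\tau$ is the tempered representation of the Levi factor built from the $\tau_j,\tau'_j,\sigma_0,\sigma'_0$, and $b=(b_1,\dots,b_t,b'_1,\dots,b'_{t'})$. Replacing $b$ by $s\in\C^{t+t'}$ gives parameters $\varphi_s,\varphi'_s$ and two families
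$$I_s=\Ind_P^{\GG}(\tau_s),\qquad \tilde I_s=\Ind_{\bar P}^{\GG}(\check\tau_{-s}),$$
which we realize on spaces independent of $s$. Let $J(s):\tilde I_s\to\check I_s$ be the standard intertwining operator. The representations $I_b$ and $\tilde I_b$ are the standard modules of $\Sigma$ and $\check\Sigma$, and $\langle f,J(b)\tilde f\rangle$ induces the duality between these two quotients. The integral $\cL(s;f,\check f)$ attached to $I_s$ is defined for imaginary $s$, and is a rational function of the $q^{-s_j}$ (see 1.5). Put
$$\Omega(s)=\frac{L(1,\Ad\varphi_s)\,L(1,\Ad\varphi'_s)}{L(\hf,\varphi_s\otimes\varphi'_s)},\qquad \cP(s;f,\tilde f)=\Omega(s)\,\cL(s;f,J(s)\tilde f).$$
If $\Sigma$ is unitary, an invariant inner product identifies $\bar\Sigma$ with $\check\Sigma$, hence $\bar I_b$ with $\tilde I_b$. This gives a meaning to the last assertion below.

\begin{thm}
Let $\varphi,\varphi'$ be arbitrary parameters, $\sigma\in\Pi^G(\varphi)$ and $\sigma'\in\Pi^{G'}(\varphi')$.

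(i) Every function $\cP(s;f,\tilde f)$ is holomorphic at $s=b$. We write $\cP_{\sigma,\sigma'}(f,\tilde f)$ for its value.

(ii) If $E(\varphi,\varphi')=-\mu(G,G')$, then $\cP_{\sigma,\sigma'}=0$.

(iii) If $E(\varphi,\varphi')=\mu(G,G')$, then $\cP_{\sigma,\sigma'}\ne0$ if and only if $(\sigma,\sigma')=(\sigma(\varphi,\boldsymbol\epsilon),\sigma'(\varphi',\boldsymbol\epsilon'))$. For this pair, $\cP_{\sigma,\sigma'}$ is a basis of $\Hom_H(I_b,\xi)\otimes\Hom_H(\tilde I_b,\xi^{-1})$.

(iv) We have $m(\sigma,\sigma')=1$ if and only if $\cP_{\sigma,\sigma'}$ is non-zero and factors through $\Sigma\otimes\check\Sigma$.

(v) If $\sigma$ and $\sigma'$ are unitary, then $\cP_{\sigma,\sigma'}(f,\bar f)\ge0$ for all $f\in I_b$.
\end{thm}

So when $m(\sigma,\sigma')=1$, the continuation depends neither on the direction from which $s$ approaches $b$ nor on the sections that lift given vectors of $\Sigma$ and $\check\Sigma$, and it is non-zero. For generic parameters $J(b)$ is an isomorphism by [MW], and we obtain the following refinement of their multiplicity statement.

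\begin{cor}
If $\varphi$ and $\varphi'$ are generic, then $\Omega(s)\cL(s;f,\check f)$ is holomorphic at $b$. Its value is a non-zero form on $\Sigma\otimes\check\Sigma$ if and only if $m(\sigma,\sigma')=1$, that is, exactly for the Gross--Prasad pair. This form is positive if $\Sigma$ is unitary.
\end{cor}

Thus the finite local factors of the Ichino--Ikeda formula are defined, positive, and detect local distinction, without any appeal to the Ramanujan conjecture. The theorem also attaches a canonical non-zero positive period to each distinguished pair of [CCW].

As in [MW], we admit the local Langlands classification for these groups and the tempered theorem of [W1]. The properties that we use are listed in 2.1. In even dimension, parameters up to conjugation by the full orthogonal group suffice. We do not treat archimedean fields, and we give no combinatorial criterion for the factorization in (iv).

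For $\dim V=\dim V'+1$, the rationality of $\cL$ is [MW], Lemma 1.7, where the denominator is left undetermined. Cai and Fan [CF] study rationality of periods in more general families. The multiplicities of standard modules are given by [MW], Proposition 1.3; see also Loeffler [Lo]. Non-tempered local periods were regularized in low rank by Qiu [Q] and Haan [H], for Whittaker models by Morimoto [Mor], and for linear groups by Boisseau [Bo]. To our knowledge, the theorem is new even for generic non-tempered parameters.

The proof compares divisors on the torus of unramified twists. In Section 1 we show that the $H$-coinvariants of a family form a module of rank one. It has an explicit element on which $\cL$ is a unit, and we locate the divisor of this element. In Section 2 we compute the effect of intertwining operators on these modules. The result is a functional equation, up to monomials, of the kind known for Rankin--Selberg integrals from the work of Soudry, Kaplan [Kap], and Morimoto and Soudry. We derive the form we need from the tempered Gross--Prasad theorem. Section 3 proves a signature statement valid for every reductive $p$-adic group, which is used only for (v). Section 4 concludes.

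\section{Periods and induction}

\subsection{Notation}

Representations are smooth and complex. Induction ($\times$, $\rtimes$) and Jacquet functors $r_Q$ are normalized, and $\ind$ is unnormalized compact induction. For a representation $\pi$ of $GL(N)$, let $\pi^{(k)}$ be its $k$-th derivative [BZ], and put $\Wh(\pi)=\pi^{(N)}$. If $\pi$ has a central character, its exponent is the real number $x$ such that $\pi\nu^{-x}$ has unitary central character.

Let $\pi$ be essentially square-integrable, so that it is the irreducible submodule of some $\rho\nu^e\times\rho\nu^{e-1}\times\dots\times\rho\nu^f$ with $\rho$ cuspidal. The representations obtained by replacing $f$ with $f+l$, $0\le l\le e-f$, will be called the \emph{upper parts} of $\pi$. They are the non-zero derivatives $\pi^{(k)}$ with $k<N$, and also the first factors of the Jacquet modules of $\pi$ ([Z], \S9). Their exponents are at least that of $\pi$. For two such representations, [JPSS], Theorem 8.2, gives the following.

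\medskip
(1) The poles of $L(x,\pi\otimes\pi')$ are simple. The point $x=\hf$ is a pole if and only if the contragredient of $\nu^{1/2}\pi^{(k)}$ is an upper part of $\pi'$ for some $k<N$. This $k$ is then unique.
\medskip

Characters of the split group $SO(2)$ are regarded as induced from $GL(1)$, so they are neither discrete nor cuspidal.

If hyperbolic planes are added to or removed from $V$ and $V'$, the larger space is still the sum of the smaller one, a line and hyperbolic planes. In Sections 1 and 2, $(V,V')$ is any of the pairs so obtained. We call $V$ and $V'$ the two \emph{sides}, and they play symmetric roles.

\subsection{Coinvariants and tempered periods}

Suppose for example that $V=V'\oplus Z$. Choose a basis $v_{-r},\dots,v_r$ of $Z$ in which $(v_k,v_{-k})$, $k\geq1$, are orthogonal hyperbolic pairs and $v_0$ is orthogonal to them, of a norm fixed as in [MW], 1.2. Let $N_H$ be the unipotent radical of the stabilizer of the flag defined by $v_r,\dots,v_1$. Then $H=G'\ltimes N_H$ and $\xi(g'n)=\psi(\sum_{k=0}^{r-1} x_k(n))$, where $x_k(n)=(nv_k,v_{-k-1})$ and $\psi$ is a non-trivial character of $F$. We fix a Haar measure on $H$.

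For a representation $\Pi$ of $\GG$, let $C(\Pi)$ and $\check C(\Pi)$ be the largest quotients on which $H$ acts by $\xi$ and by $\xi^{-1}$. Two choices of the embedding and of the basis are conjugate under $O(V)$. They even give $SO(V)$-conjugate pairs $(H,\xi)$, since $-1_Z$ preserves $(H,\xi)$. So $C$ is independent of these choices up to natural isomorphism, and is unchanged by conjugation under $O(V)\times O(V')$. The character $\xi^{-1}$ corresponds to another choice of basis, so whatever we prove for $C$ holds for $\check C$. An irreducible $\check\sigma$ is conjugate to $\sigma$ under $O(V)$ [MVW]. Hence $\dim\check C(\check\Sigma)=\dim C(\Sigma)=m(\sigma,\sigma')$.

Let $H_c\subset H$ be the subgroup on which all the $x_k$ have valuation at least $-c$. We use the following results of [W2], 5.1 and 5.7. If $\Pi$ is tempered of finite length, then
$$\cL(v,\check v)=\int_{H_c}\langle\Pi(h)v,\check v\rangle\xi(h)^{-1}dh$$
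converges absolutely and is independent of $c$ for $c$ large. It defines a bilinear form on $C(\Pi)\times\check C(\check\Pi)$. If $\Pi$ is irreducible, this form is non-zero if and only if $C(\Pi)\ne0$.

\subsection{The basic filtration}

Assume that $\dim V=\dim V'+1$ and $V=X\oplus V_0\oplus Y$, with $X,Y$ isotropic of dimension $N\geq1$. Let $\pi$ and $\sigma$ be representations of $GL(N)$ and $SO(V_0)$. Let $G'_{(k)}$ be the group of the space obtained from $V'$ by removing $N-k$ hyperbolic planes. For $1\le k\le N$, let $H_k\subset G'_{(k)}$ be the Bessel subgroup relative to $V_0$, and put $\mu_k=\ind_{H_k}^{G'_{(k)}}(\sigma\otimes\xi^{-1})$. Put $\mu_0=\sigma|_{G'_{(0)}}$. For every $k$ and every representation $\sigma''$ of $G'_{(k)}$,
$$(\mu_k\otimes\sigma'')_{G'_{(k)}}=C(\sigma\boxtimes\sigma'').\eqno(1)$$

By the orbit analysis of [MW], 1.4, the restriction of $\pi\rtimes\sigma$ to $G'$ has a natural filtration. Its bottom layer is $\Wh(\pi)\otimes\mu_N$, and the other layers are
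$$\nu^{1/2}\pi^{(k)}\rtimes\mu_k,\qquad 0\le k\le N-1.\eqno(2)$$
The layer $k=0$ occurs once for each $G'$-orbit of isotropic $N$-dimensional subspaces of $V'$. The others come from the open orbit, through the filtration of $\pi$ restricted to the mirabolic subgroup $P_N$. To check the shift, put $d_0=\dim V_0$. The modulus character in $G$ and the normalization of derivatives contribute $\nu^{(d_0+N-1+k)/2}$, while normalized induction to $G'$ absorbs $\nu^{(d_0+N-2+k)/2}$.

The inclusion of the bottom layer gives a map, natural in $\pi,\sigma,\sigma'$,
$$\iota:\Wh(\pi)\otimes C(\sigma\boxtimes\sigma')\to C((\pi\rtimes\sigma)\boxtimes\sigma').$$
There is a similar map $\check\iota$ for $\check C$ and $\psi^{-1}$. The next lemma is a quantitative form of [W2], 5.3 and 5.4.

\begin{lem}
Let $\pi=\tau\nu^s$ with $\tau$ irreducible tempered and $s$ imaginary. Fix bases of $\Wh(\tau)$ and $\Wh(\check\tau)$. There is $c_\tau\ne0$, independent of $s$, such that $\cL(\iota x,\check\iota\check x)=c_\tau\cL(x,\check x)$ for all tempered $\sigma,\sigma'$ of finite length. If $\check\iota$ is the complex conjugate of $\iota$, then $c_\tau>0$.
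\end{lem}

\begin{proof}
Let $U\subset P_N$ be the upper unipotent subgroup. The bottom layers of $\pi$ and $\check\pi$ are $\ind_U^{P_N}\psi^{\pm1}$. By Frobenius reciprocity, the pairing of $\pi$ with $\check\pi$ restricts on them to a multiple $c_\tau$ of the integral over $U\backslash P_N$. The constant does not depend on $s$. Unitarity of $\tau$ shows that it is non-zero, and positive in the stated case. The pairing of the induced representations can be computed on the open orbit. So its restriction to the bottom layers is $c_\tau\int_{H_N\backslash G'}$.

Let $x=v\otimes v'$ and $\check x=\check v\otimes\check v'$. Let $K\subset G'$ be a compact open subgroup fixing $v'$ and $\check v'$, and let $e_K$ be its idempotent. Then $\iota x$ is the class of $\phi\otimes v'$, where
$$\phi(g)=\int_{H_N}e_K(h^{-1}g)\,\xi(h)^{-1}\sigma(h)v\,dh.$$
Define $\check\phi$ likewise. Unfolding gives
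$$\langle g\phi,\check\phi\rangle=c_\tau\int_{H_N}\langle\sigma(h)v,\check v\rangle\xi(h)^{-1}\int_{G'}e_K(y)e_K(h^{-1}yg)\,dy\,dh.$$
Let $\mathcal O$ be a double coset of $K$. The integral of the inner expression over $g\in\mathcal O$ is $1_{\mathcal O}(h)$, and $\langle\sigma'(g)v',\check v'\rangle$ is constant on $\mathcal O$. Hence
$$\cL(\iota x,\check\iota\check x)=c_\tau\sum_{\mathcal O}\int_{H_N\cap\mathcal O}\langle\sigma(h)v,\check v\rangle\langle\sigma'(h)v',\check v'\rangle\xi(h)^{-1}dh.$$
Let $A$ be the torus acting diagonally on the $v_k$, $k\ne0$, of the pair $(V',V_0)$. Conjugation by $A\cap K$ preserves $H_N\cap\mathcal O$ and both coefficients. It multiplies the $x_k$ by arbitrary elements close to $1$. Averaging over $A\cap K$ therefore kills the complement of $(H_N)_c$, for a $c$ depending only on $K$. The sum is then $\cL(x,\check x)$.
\end{proof}

\subsection{Arbitrary dimensions}

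We use the auxiliary induction of [GGP1], \S15, and [MW], 1.5. Fix a finite set $\mathcal S$ of inertial classes of cuspidal representations of linear groups, stable under duality. We consider only representations for which the linear factors of the cuspidal supports lie in $\mathcal S$. Choose unitary characters $\chi,\chi'$ of $F^\times$ whose classes lie outside $\mathcal S$, with $\chi'$ outside the classes of $\chi^{\pm1}$. Write $\chi^{[a]}=\chi\times\dots\times\chi$ ($a$ factors). We claim that there are natural isomorphisms
$$C(\sigma\boxtimes\sigma')\simeq C((\chi^{[a]}\rtimes\sigma)\boxtimes(\chi'^{[a']}\rtimes\sigma')),\eqno(1)$$
which preserve $\cL$ up to a non-zero constant in the tempered case.

Indeed, add copies of $\chi$ (or of $\chi'$) to the smaller side until it exceeds the other by one. The corresponding map of 1.3 is an isomorphism, because the layers 1.3(2) lie in Bernstein components that do not meet the representation on the other side. Repeating this operation, we reach every pair of sufficiently large consecutive dimensions. Both members of (1) thus lead to the same pair of representations, which proves the claim. Together with the last assertion of Lemma 1.3 and the positivity in codimension one ([II], Proposition 1.1), this also gives:

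\medskip
(2) $\cL(v,\bar v)\ge0$ for any invariant inner product on a tempered representation of finite length.
\medskip

The supports of $\pi$ and $\chi^{[a]}$ are inertially disjoint, so there is an isomorphism $\pi\times\chi^{[a]}\simeq\chi^{[a]}\times\pi$ which is natural in $\pi$. Given $\pi,\sigma,\sigma'$ on groups of any size, choose $a,a'$ so that $\pi$, $\chi^{[a]}\rtimes\sigma$ and $\chi'^{[a']}\rtimes\sigma'$ are in the situation of 1.3, with $\dim V_0\ge3$. Composing the map of 1.3 with these isomorphisms, we get a natural map
$$\iota:\Wh(\pi)\otimes C(\sigma\boxtimes\sigma')\to C((\pi\rtimes\sigma)\boxtimes\sigma').$$
Its cokernel can be computed in the situation of 1.3, with exactly one orbit or none contributing to the layer $k=0$. There is a similar map with $\pi$ on the other side.

Lemma 1.3 remains true, with $c_\tau$ replaced by a non-zero monomial in $q^{-s}$. Indeed, $\tau\nu^s\times\chi^{[a]}$ is irreducible for all $s$. So the commutation isomorphisms change the pairing by a rational function with no zero or pole.

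\subsection{Families}

Fix irreducible tempered representations $\sigma_0,\sigma'_0$ on a pair $(V_0,V'_0)$. We call $(\sigma_0,\sigma'_0)$ the \emph{core}. Fix unitary discrete series $\tau_1,\dots,\tau_k$ of linear groups, each assigned to one side, and take $\mathcal S$ large enough for these data. Put
$$\pi_i=\tau_i\nu^{s_i},\quad z_i=q^{-s_i},\quad R=\C[z_1^{\pm1},\dots,z_k^{\pm1}],$$
and $\pi_{-i}=\check\pi_i$, $s_{-i}=-s_i$, $z_{-i}=z_i^{-1}$. We write $\doteq$ for equality up to a unit of $R$. For each $i$, add to the appropriate side a hyperbolic space $X_i\oplus X_{-i}$, with $\pi_{\pm i}$ acting through $GL(X_{\pm i})$.

A \emph{word} is a sequence $w=(i_1,\dots,i_k)$ in which each of $1,\dots,k$ appears once, with a sign. Ordering the $X_{i_l}$ on each side as in $w$ defines a parabolic subgroup $P_w$. Let $\Pi_w$ be the family induced from $P_w$ by the $\pi_{i_l}$ and the core. It is an $R[\GG]$-module. Put $C_w=C(\Pi_w)$. The fibre of $C_w$ at $s$ is $C(\Pi_{w,s})$. The contragredient family $\check\Pi_w$ is of the same kind, with $\check\pi_i$ in place of $\pi_i$ and with core $(\check\sigma_0,\check\sigma'_0)$. Put $\check C_w=\check C(\check\Pi_w)$.

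If $w=(i,w')$, then 1.4 gives $\iota:C_{w'}[z_i^{\pm1}]\to C_w$. We say that $\iota$ is \emph{onto at $s$} if its cokernel is killed by an element of $R$ that does not vanish at $s$. Below, $j$ runs over the letters of $w'$ on the side opposite to $i$, taken with both signs.

\begin{lem}
(i) The map $\iota$ is onto outside finitely many divisors of the form $z_i=c$ or $z_iz_j=c$.

(ii) It is onto at $s$ if $\re s_i+\hf>0$ and $\re s_i+\hf>|\re s_j|$ for all $j$.
\end{lem}

\begin{proof}
We work in the situation of 1.3, and call $\sigma'$ the family on the opposite side. The cokernel of $\iota$ is the space of coinvariants of $\mathcal U\otimes\sigma'$, where $\mathcal U$ is the quotient by the bottom layer. Consider a layer $A\rtimes\mu_l$ of $\mathcal U$, induced from $Q$ with Levi factor $M=GL(n)\times G'_{(l)}$. Thus $A=\nu^{1/2}\pi_i^{(l)}$. Shapiro's lemma gives
$$H_*(G',(A\rtimes\mu_l)\otimes\sigma')=H_*(M,(A\boxtimes\mu_l)\otimes r_Q\sigma').$$
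By the geometric lemma, $r_Q\sigma'$ has a finite filtration with quotients $B\boxtimes\sigma''$. Each $B$ is a product of upper parts of the $\pi_j$, of characters $\chi'^{\pm1}$, and possibly of an irreducible linear factor of a Jacquet module of the core. We call such a pair $(A,B)$ a \emph{term}. The Bernstein centre of $GL(n)$ acts on $A$ and on $B$ through characters with values in $R$. Hence:

\medskip
(1) If $\check A$ and $B$ have different cuspidal supports at $s$, then the homology of the term is killed by an element of $R$ that does not vanish at $s$, and the homology of its fibre at $s$ is zero.
\medskip

Equality of the supports forces one of the equations in (i). It also forces the exponents of $A$ and $B$ to have sum zero. The exponent of $A$ is at least $\re s_i+\hf$. By Casselman's criterion, that of $B$ is at least $-\max(0,|\re s_j|)$. This proves (ii).
\end{proof}

By the Leibniz rule, the same proof applies to the map $\iota$ attached to a product $\pi_i\times\pi_{i'}$. That map is therefore onto when $\re s_i$ and $\re s_{i'}$ are both large compared with the other variables.

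Call $s$ \emph{dominant} for $w$ if $\re s_{i_1}\ge\dots\ge\re s_{i_k}\ge0$. Imaginary points are dominant. At a dominant point, all the successive maps $\iota$ are onto. So:

\medskip
(2) If $m(\sigma_0,\sigma'_0)=0$, then $C(\Pi_{w,s})=0$ for all dominant $s$. In particular $\cL(s)=0$ for imaginary $s$.
\medskip

\emph{Until the end of Section 2 we assume that $m(\sigma_0,\sigma'_0)=1$.} Fix bases of the coinvariants of the core and of its contragredient. Applying the maps $\iota$ and $\check\iota$ successively gives elements $e_w\in C_w$ and $\check e_w\in\check C_w$. By 1.2 and 1.4, on imaginary $s$ we have
$$\cL(e_w,\check e_w)\doteq1.\eqno(3)$$
Imaginary points are Zariski dense, so $e_w$ has zero annihilator. For each dominant $s$ there is $\beta\in R$ with $\beta(s)\ne0$ and $\beta C_w\subset Re_w$. The same holds for $\check e_w$ at imaginary points. We conclude:

\medskip
(4) The module $C_w$ has rank one. Its localization at a dominant point is free with basis $e_w$. The form $\cL$ extends to a form $\cL_w$ on $C_w\times\check C_w$ with values in the fraction field of $R$, and $\cL_w$ is regular at imaginary points.

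\subsection{The divisor of $\iota$}

Let $\bar C_w$ be the quotient of $C_w$ by its torsion. It is contained in $\beta^{-1}Re_w$, so it is finitely generated. In particular, all fibres of $C_w$ are non-zero. For a prime divisor $D$ of $\operatorname{Spec}R$, the localization of $\bar C_w$ at $D$ is free of rank one. Using bases of these localizations, we define the order $v_D$, and then the divisor, of a non-zero rational element, linear map or bilinear form. Divisors add under composition. By 1.5(3),
$$\dv\cL_w=-\dv e_w-\dv\check e_w.\eqno(1)$$
Let $\fa(\pi_i)$ be the divisor of $e_{(i)}$ in the family with the single letter $i$ and the same core. By Lemma 1.5, it is supported in $\re s_i\le-\hf$. We pull it back to $\operatorname{Spec}R$.

\begin{prop}
For $w=(i,w')$, we have
$$\dv\iota=\fa(\pi_i)-\sum_j\dv L(\hf,\pi_i\otimes\pi_j),$$
where $j$ runs over the letters of $w'$ opposite to $i$, taken with both signs.
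\end{prop}

\begin{proof}
Only the divisors of Lemma 1.5(i) can occur.

\emph{First case: $D$ is given by $z_iz_j=c$.} Suppose that $(A,B)$ is a term for which $\check A$ and $B$ have the same support all along $D$. A uniformizer of the centre of $GL(n)$ acts on $A\otimes B$ by a constant times $z_i^n\prod z_l^{n_l}$, with $\sum|n_l|\le n$. This is constant on $D$ only if $B$ comes entirely from $\pi_j$. So $B$ is an upper part of $\pi_j$, and $\check A\simeq B$ along $D$. By 1.1(1), such a term exists exactly when $D$ is a pole of $L(\hf,\pi_i\otimes\pi_j)$, and it is then unique. If there is no such term, $v_D(\iota)=0$ by 1.5(1).

Suppose that it exists. Localized at $D$, the cokernel of $\iota$ is a quotient of the coinvariants of this term. These are killed by $(z_iz_j)^n-c^n$, which vanishes to order one along $D$. Thus $v_D(\iota)\le1$.

Let $s$ be a general point of $D$. All the other terms have zero homology at $s$. By 1.3(1), the cokernel of $\iota_s$ is therefore $C(\sigma\boxtimes\sigma'')$. Here $\sigma\boxtimes\sigma''$ is obtained from $\Pi_{w',s}$ by removing $B$ from the segment of $\pi_j$. It is a fibre of a family with the same core, so this cokernel is non-zero. On the other hand, $i$ and $j$ are on opposite sides, so $D$ projects onto the torus of twists of each side. By generic irreducibility ([R], VI.8.5), $\Pi_{w,s}$ is irreducible, and so $\dim C(\Pi_{w,s})\le1$. Hence $\iota_s=0$. If $v_D(\iota)$ were zero, $\iota_s$ would map onto the non-zero fibre of $\bar C_w$ at a general point of $D$. Therefore $v_D(\iota)=1$.

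\emph{Second case: $D$ is given by $z_i=c$.} Let $u$ be $w$ or the word $(w',i)$. By Lemma 1.5(i), only the step that adds the letter $i$ contributes to $v_D(e_u)$. So $v_D(e_w)=v_D(\iota)$ and $v_D(e_{(w',i)})=v_D(\fa(\pi_i))$. Taking the other variables imaginary in Lemma 1.5(ii), we see that $v_D(e_u)=0$ unless $\re s_i\le-\hf$ on $D$. Likewise $v_D(\check e_u)=0$ unless $\re s_i\ge\hf$ on $D$. By (1), it remains to show that $v_D(\cL_u)$ is the same for the two words. The intertwining operator between the two families, and its inverse, have singularities only along divisors $z_i/z_l=c'$. Together with its inverse transpose, this operator preserves matrix coefficients, hence $\cL$. This gives the required equality.
\end{proof}

\section{Intertwining operators and $\gamma$-factors}

\subsection{Properties of the parametrization}

Let $S_a$ be the irreducible representation of $SL(2,\C)$ of dimension $a$, with $S_0=0$. On the odd-dimensional side put $r=\operatorname{Sym}^2$, and on the even-dimensional side put $r=\wedge^2$. Then $\Ad\varphi=r(\varphi)$. Let $M$ and $N$ be even-dimensional self-dual representations of the Weil--Deligne group, one symplectic and the other orthogonal. Put
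$$E(M,N)=\varepsilon(\hf,M\otimes N,\psi)\,\det M(-1)^{\dim N/2}\det N(-1)^{\dim M/2}.$$
If $\varphi$ is discrete, the elements of its component group are identified with its even-dimensional subrepresentations $M$. Then $\boldsymbol\epsilon(M)=E(M,\varphi')$, and symmetrically for $\boldsymbol\epsilon'$. We use the following facts.

\medskip
(1) For tempered parameters, $m(\sigma,\sigma')=1$ if and only if $E(\varphi,\varphi')=\mu(G,G')$ and $(\sigma,\sigma')=(\sigma(\varphi,\boldsymbol\epsilon),\sigma'(\varphi',\boldsymbol\epsilon'))$ ([W1], 4.9).

(2) Let $\sigma$ be an irreducible subquotient of $\pi\rtimes\sigma_1$, with $\pi,\sigma_1$ irreducible. Then the Weil--Deligne representations $\varphi_\sigma$ and $\pi\oplus\varphi_{\sigma_1}\oplus\check\pi$ have the same semisimplification ([MW], 2.3). Recall that $\gamma$-factors depend only on the semisimplification.

(3) If $\sigma$ is discrete and $\sigma\subset\rho\nu^x\rtimes\sigma_1$, with $\rho$ cuspidal and $\sigma_1$ irreducible, then $\sigma_1$ is tempered ([MW], 2.2).

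(4) Let $\sigma=\sigma(\varphi,\epsilon)$ be cuspidal. If $\rho\otimes S_a\subset\varphi$ with $a\ge2$, then $\rho\otimes S_{a-2}\subset\varphi$ and $\epsilon(\rho\otimes S_a\oplus\rho\otimes S_{a-2})=-1$.

(5) Let $\sigma$ be as in (4), and let $\pi=\rho\nu^s$ with $\rho$ unitary cuspidal. The intertwining operators $J$, $J^-$ between the representations induced by $\pi\boxtimes\sigma$ from two opposite parabolic subgroups are holomorphic for $\re s\ne0$. Moreover
$$J^-J\doteq\gamma(0,\fn)^{-1}\gamma(0,\check\fn)^{-1},\qquad\fn=\pi\otimes\varphi\oplus r(\pi).$$

(6) Suppose further that $\rho$ is self-dual. Let $\alpha$ be the largest $a\geq1$ with $\rho\otimes S_a\subset\varphi$. If there is none, put $\alpha=0$ when $\rho\otimes S_2$ has the type of $\varphi$, and $\alpha=-1$ otherwise. If $\alpha\ge0$, then $\rho\nu^{(\alpha+1)/2}\rtimes\sigma$ has length two and its submodule $\delta$ is discrete. The parameter and the character of $\delta$ are obtained from $(\varphi,\epsilon)$ by replacing $\rho\otimes S_\alpha$ with $\rho\otimes S_{\alpha+2}$. For $\alpha=0$, the new character is trivial on $\rho\otimes S_2$.
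\medskip

Properties (4)--(6) come from Moeglin's description of the classification [M]. See [X], \S\S3, 7, 8, for quasi-split groups, and [MR] for inner forms. They are part of what we admit.

\subsection{The divisor of an intertwining operator}

For two words $w,u$, let $J_{u|w}:\Pi_w\to\Pi_u$ be the standard intertwining operator. It is rational, with a rational inverse, and it is multiplicative along minimal galleries ([W3], IV). So it induces a rational map from $C_w$ to $C_u$, which has a divisor. Let $\ff(\pi_i)$ be the divisor of $J_{(-i)|(i)}$ in the family with one letter.

\begin{prop}
We have
$$\dv J_{u|w}=\sum_i\ff(\pi_i)-\sum_{\{i,j\}}\dv\gamma(0,\pi_i\otimes\pi_j).$$
The first sum is over the letters $i$ of $w$ such that $-i$ is a letter of $u$. The second is over the pairs of signed indices on the same side, with $j\ne\pm i$, such that the root $s_i+s_j$ is positive for $P_w$ and negative for $P_u$.
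\end{prop}

\begin{proof}
By multiplicativity, we may assume that $J=J_{u|w}$ exchanges two consecutive letters of one side, or changes the sign of the last letter of one side. The family does not depend on how the two sides are shuffled. So we may assume that the two letters are consecutive in $w$, or that the letter is the last one of $w$.

Suppose that $w=(l,w')$ and $u=(l,u')$. By naturality, $J\circ\iota=\iota\circ J_{u'|w'}$. By Proposition 1.6, the two maps $\iota$ have the same divisor. Hence $\dv J=\dv J_{u'|w'}$, and we may delete $l$. This settles the change of sign.

It reduces the other case to $w=(i,j,w'')$ and $u=(j,i,w'')$. Then $J$ is induced by the operator $\pi_i\times\pi_j\to\pi_j\times\pi_i$, and only divisors $D$ of the form $z_i/z_j=c$ can occur. Such a divisor contains points at which $\re s_i$ and $\re s_j$ are both large. So the maps $\iota$ attached to $\pi_i\times\pi_j$ and to $\pi_j\times\pi_i$ are onto at the generic point of $D$. By naturality in $\pi$, $v_D(J)$ is the order of the map $\Wh(\pi_i\times\pi_j)\to\Wh(\pi_j\times\pi_i)$. These modules are free of rank one, with coordinates given by the Jacquet integrals. The map is the inverse of Shahidi's local coefficient, and that coefficient equals $\gamma(0,\pi_i\otimes\check\pi_j)$ up to a monomial [S].
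\end{proof}

\subsection{The functional equation}

Consider a family with one letter $\pi=\pi_1$, say on the side of $\sigma_0$. Let $\varphi_0,\varphi'_0$ be the parameters of the core. Put
$$\Gamma(\pi)=\frac{\gamma(\hf,\pi\otimes\varphi'_0)}{\gamma(0,\pi\otimes\varphi_0)\,\gamma(0,r(\pi))}.$$

\begin{prop}
Modulo torsion, $J_{(-1)|(1)}e_{(1)}\doteq\Gamma(\pi)e_{(-1)}$. Equivalently,
$$\ff(\pi)+\fa(\pi)-\fa(\check\pi)=\dv\Gamma(\pi).$$
\end{prop}

The proof occupies the rest of the section.

\subsection{Root numbers}

\begin{lem}
Let $M,N$ be as in 2.1, with $N$ a sum of irreducible self-dual representations. Let $M^+$ be obtained from $M$ by replacing a summand $\rho\otimes S_a$ with $\rho\otimes S_{a+2}$, where $\rho$ is irreducible self-dual, $a\geq0$, and $\rho\otimes S_{a+2}$ has the type of $M$. Then $E(M^+,N)=(-1)^nE(M,N)$, where $n$ is the multiplicity of $\rho\otimes S_{a+1}$ in $N$.
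\end{lem}

\begin{proof}
Let $\rho'\otimes S_{a'}$ be a summand of $N$, and put $\theta=\rho\otimes\rho'$. The Clebsch--Gordan formula gives
$$\varepsilon(\theta\otimes S_a\otimes S_{a'})=\varepsilon(\theta)^{aa'}\eta^{aa'-\min(a,a')},$$
where $\eta$ is the determinant of $-\mathrm{Frob}$ on the inertia invariants of $\theta$. Since $\theta$ is self-dual, $\eta=-1$ if $\rho'\simeq\rho$, and $\eta=1$ otherwise. Also $\varepsilon(\theta)^2=\det\theta(-1)$. The difference $\min(a+2,a')-\min(a,a')$ is odd only when $a'=a+1$. Therefore $\varepsilon(M\otimes N)$ gets multiplied by $(-1)^n\det N(-1)^{\dim\rho}$. The factor $\det N(-1)^{\dim M/2}$ gets multiplied by $\det N(-1)^{\dim\rho}$, and $\det M$ does not change.
\end{proof}

Suppose that the core is cuspidal, and let $\rho$ be self-dual. Let $\mathcal J$ and $\mathcal J'$ be the sets of $a\ge1$ such that $\rho\otimes S_a$ occurs in $\varphi_0$, respectively in $\varphi'_0$. Their elements have opposite parities. Let $a\in\mathcal J$ with $a\ge2$. By 2.1(1), 2.1(4) and the lemma,
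$$-1=E(\rho\otimes S_a\oplus\rho\otimes S_{a-2},\varphi'_0)=(-1)^{n}E(\rho\otimes S_{a-2}\oplus\rho\otimes S_{a-2},\varphi'_0)=(-1)^n,$$
where $n$ is the multiplicity of $\rho\otimes S_{a-1}$ in $\varphi'_0$. So $a-1\in\mathcal J'$. By symmetry,
$$\mathcal J\sqcup\mathcal J'=\{1,2,\dots,m\}\quad\text{for some }m\ge0.\eqno(1)$$
This interlacing is known; see [GGP2], \S7.

\subsection{The case of a cuspidal core}

Suppose that $\sigma_0$ and $\sigma'_0$ are cuspidal and that all letters are on the side of $\sigma_0$. In the proof of Lemma 1.5, every $B$ is then a product of characters $\chi'^{\pm1}$. So every $\iota$ is onto everywhere, $C_w$ is free with basis $e_w$, and $\fa=0$.

\emph{First let $\pi=\rho\nu^s$ be cuspidal.} Write $Je_{(1)}=g(s)e_{(-1)}$ and $J^-e_{(-1)}=g^-(s)e_{(1)}$. We have $\gamma(\hf,\pi\otimes\varphi'_0)\gamma(\hf,\check\pi\otimes\varphi'_0)\doteq1$, so 2.1(5) gives
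$$gg^-=J^-J\doteq\Gamma(\pi)\Gamma(\check\pi).\eqno(1)$$
After a unitary twist of $\rho$, it suffices to compare the orders of $g$ and $\Gamma(\pi)$ at real points. By (1) and the symmetry between the letters $1$ and $-1$, we may assume $s\ge0$.

On the imaginary axis $J^-$ is the adjoint of $J$, so $J$ is a scalar multiple of a unitary operator. If $J^-J$ has order $2l$ at $0$, then $s^{-l}J$ is regular and invertible at $0$. Thus the order of $g$ at $0$ is half that of (1). For $s>0$, both $g$ and $g^-$ are holomorphic. If $\rho$ is not self-dual, $\Gamma(\pi)$ and $\Gamma(\check\pi)$ have no real zero or pole, and we are done.

Let $\rho$ be self-dual. Let $\mathsf p\in\{0,1\}$ be the parity of the integers $a$ for which $\rho\otimes S_a$ has the type of $\varphi_0$. Then $r(\rho)$ contains the trivial representation exactly when $\mathsf p=0$. Put $y=2s$, and write $\sim$ for equality up to a function with no real zero or pole. We have
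$$\Gamma(\pi)\sim\Big(\frac{y-1}{y}\Big)^{1-\mathsf p}\prod_{a\in\mathcal J}\frac{y-a-1}{y+a-1}\prod_{a\in\mathcal J'}\frac{y+a}{y-a}.$$
By 2.4(1) the product telescopes. It equals $(y-m-1)/y$ if $m\equiv\mathsf p \pmod 2$, and $(y+m)/y$ otherwise. With $\alpha$ as in 2.1(6) and $x_0=(\alpha+1)/2$, this reads
$$\Gamma(\pi)\sim\frac{s-x_0}{s}\ \text{ if }m=\alpha,\qquad\Gamma(\pi)\sim\frac{s+x_0}{s}\ \text{ if }m=\alpha+1.$$
So $gg^-\sim(s^2-x_0^2)/s^2$. The orders of $g$ and $\Gamma(\pi)$ therefore agree at every $s\geq0$, except possibly at $x_0$ when $x_0>0$. At that point $g$ has order $0$ or $1$.

The cokernel of $J(x_0)$ is $\delta\boxtimes\sigma'_0$, with $\delta$ as in 2.1(6). Since $C$ is right exact, $g(x_0)=0$ if and only if $m(\delta,\sigma'_0)=1$. If $m=\alpha$, then $\alpha+1\notin\mathcal J'$. By Lemma 2.4, passing from $\varphi_0$ to the parameter of $\delta$ changes neither $E$ nor the two Gross--Prasad characters. So $m(\delta,\sigma'_0)=1$ by 2.1(1) and 2.1(6). If $m=\alpha+1$, then $\alpha+1\in\mathcal J'$, the sign $E$ changes, and $m(\delta,\sigma'_0)=0$. In both cases $g$ has the order of $\Gamma(\pi)$.

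\emph{Now let $\pi=\tau\nu^s$ be any letter.} It is a quotient of $\rho\nu^{u_1}\times\dots\times\rho\nu^{u_a}$ along the curve $u_l=s+l-(a+1)/2$, for some unitary cuspidal $\rho$. Regard the $u_l$ as independent variables. The operator between the two opposite parabolic subgroups with linear factor $GL(a\dim\rho)$ is $J_{(-a,\dots,-1)|(1,\dots,a)}$. By Proposition 2.2 and the cuspidal case, it acts on the bases by a unit times
$$\prod_l\Gamma(\rho\nu^{u_l})\prod_{l<l'}\gamma(0,\rho\nu^{u_l}\otimes\rho\nu^{u_{l'}})^{-1}=\Gamma\Big(\bigoplus_l\rho\nu^{u_l}\Big).$$
This operator is regular at the generic point of the curve, and it commutes with the quotient map onto $\pi$. On coinvariants, the quotient map gives surjections between free $\C[q^{\pm s}]$-modules of rank one, hence isomorphisms. The restriction of the above factor to the curve is $\Gamma(\pi)$. This proves Proposition 2.3 for a cuspidal core.

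\subsection{The general case}

We argue by induction on $\dim V_0+\dim V'_0$. Suppose that the core is not cuspidal. We first show the following.

\medskip
(1) There are a smaller tempered core, a letter $\pi_2=\tau_2\nu^{s_2}$ and a real number $x$, such that $\sigma_0\boxtimes\sigma'_0$ is a quotient of the fibre of $\Pi_{(2)}$ at $s_2=x$, and the map $\iota$ of this family is onto at $x$.
\medskip

If one member of the core is not discrete, it is a direct factor of some $\tau_2\rtimes\sigma_1$ with $\sigma_1$ tempered, and we take $x=0$. Suppose that both are discrete. Consider the cuspidal representations $\rho\nu^y$, with $\rho$ unitary, that occur as the linear factor of a Jacquet module of $\sigma_0$ or of $\sigma'_0$. Choose one with $y$ minimal. (A similar choice is made in [CCW].) Say that it occurs for $\sigma_0$. It then also occurs for $\check\sigma_0$, so $\check\sigma_0\subset\rho\nu^y\rtimes\check\sigma_1$, and $\sigma_1$ is tempered by 2.1(3). Thus $\sigma_0$ is a quotient of $\check\rho\nu^{-y}\rtimes\sigma_1$. In the proof of Lemma 1.5, the only non-zero $A$ has contragredient $\rho\nu^{y-1/2}$. By minimality, no $B$ has this support. So (1) holds with $\tau_2=\check\rho$ and $x=-y$.

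By (1), the smaller core has multiplicity one. Moreover, the image of $e_{(2)}$ in $C(\sigma_0\boxtimes\sigma'_0)$ is non-zero.

Consider the words $(\pm1,2)$ over the smaller core, with $\pi_1=\pi$. Define $g(s_1,s_2)$ by $Je_{(1,2)}=g\,e_{(-1,2)}$ modulo torsion. Let $\Gamma_1$ be the factor of 2.3 for the smaller core. Propositions 1.6 and 2.2 and the induction hypothesis give
$$g\doteq\Gamma_1(\pi)\,\gamma(0,\pi\otimes(\pi_2\oplus\check\pi_2))^{-1}$$
if the two letters are on the same side. If they are on opposite sides, they give
$$g\doteq\Gamma_1(\pi)\,\frac{L(\hf,\check\pi\otimes(\pi_2\oplus\check\pi_2))}{L(\hf,\pi\otimes(\pi_2\oplus\check\pi_2))}\doteq\Gamma_1(\pi)\,\gamma(\hf,\pi\otimes(\pi_2\oplus\check\pi_2)).$$
By 2.1(2), in both cases $g(s_1,x)\doteq\Gamma(\pi)$.

Let $D$ be the divisor $z_2=q^{-x}$. By (1) and Lemma 1.5(i), the localizations of $C_{(\pm1,2)}$ at $D$ are free with bases $e_{(\pm1,2)}$. The operator $J$ is regular at $D$. We may therefore restrict the identity defining $g$ to $D$, and apply the quotient map onto the original core. This map commutes with $J$ and with $\iota$. So it sends $e_{(\pm1,2)}$ to the same non-zero constant multiple of $e_{(\pm1)}$. Proposition 2.3 follows. \hfill$\square$

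\section{Unitary representations}

In this section $\GG$ is any connected reductive group over $F$. We adapt Vogan's signature argument [V], which Barbasch and Moy [BM] brought to the $p$-adic setting. The use of functions supported on compact elements is close to that of Ciubotaru [C].

\subsection{A family of Hermitian forms}

Let $\Sigma$ be irreducible, with a non-zero invariant Hermitian form $h$ and Langlands data $(P,\tau,\lambda)$. Put $I_t=\Ind_P^\GG(\tau_{t\lambda})$. By uniqueness of Langlands data, some element of $\GG$ carries $(P,\tau,\lambda)$ to $(\bar P,\tau,-\lambda)$. It defines isomorphisms $a_t:\overline{I_{\bar t}}\to\Ind_{\bar P}^\GG(\check\tau_{-t\lambda})$ that are holomorphic in $t$. Consider the invariant forms $\langle f,J(t\lambda)a_t\bar f'\rangle$ on $I_t\times I_{\bar t}$.

For real $t>0$, such a form is regular and non-zero, and it factors through the Langlands quotient. It is thus a multiple of a Hermitian form. Divide by its value at a suitable pair $(f_0,f_0)$, and then remove the finitely many zeros and poles in $[0,1]$ by a real rational function of $t$. We obtain forms
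$$h_t(f,f')=u(t)\langle f,J(t\lambda)a_t\bar f'\rangle$$
that are holomorphic near $[0,1]$, non-zero on $[0,1]$, and satisfy $h_t(f,f')=\overline{h_{\bar t}(f',f)}$. The scalar $u$ has no zero or pole on $(0,1]$. We normalize it so that $h_1$ is the pull-back of $h$.

For small non-zero imaginary $t$, the operator $u(t)J(t\lambda)a_t$ is a scalar multiple of a unitary operator. So is its non-zero limit at $t=0$. Hence $h_0$ is non-degenerate.

\begin{prop}
If $h$ is positive definite, then so is $h_0$.
\end{prop}

\subsection{A test function}

Fix a Weyl-invariant norm on the space of real unramified characters of a minimal Levi subgroup. For $\Sigma$ irreducible with Langlands data $(P,\tau,\lambda)$, let $\kappa(\Sigma)$ be the squared norm of the real part of the cuspidal support of $\tau$. The corresponding squared norm for $\Sigma$ itself is $\kappa(\Sigma)+\|\lambda\|^2$. The other constituents $\Sigma'$ of the standard module of $\Sigma$ have Langlands exponents of smaller norm ([BW], XI.2.13). So
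$$\kappa(\Sigma')>\kappa(\Sigma).\eqno(1)$$
The function $\kappa$ takes finitely many values on each Bernstein component ([W3], VIII.1.2).

Standard modules form a basis of the Grothendieck group. Grade it by giving the standard module of $\Sigma$ the degree $\kappa(\Sigma)$, and let $p_\kappa$ be the projection onto degree $\kappa$. Do the same for Levi subgroups. The projections commute with unramified twists. They also commute with parabolic induction, because tempered induction does not change the cuspidal support.

\begin{lem}
Let $K$ be a compact open subgroup and $\kappa\geq0$. There is a finite sum $\phi=\sum\phi_j$, with each $\phi_j$ smooth and supported in a compact open subgroup $K_j$, such that $\tr\Sigma(\phi)=\dim(p_\kappa\Sigma)^K$ for all $\Sigma$.
\end{lem}

\begin{proof}
The linear form $\Sigma\mapsto\dim(p_\kappa\Sigma)^K$ is supported on finitely many Bernstein components. It is constant on each family $\Ind_Q^\GG(\varrho\otimes\omega)$, where $\omega$ runs over the unramified characters of the Levi factor $M$. By the trace Paley--Wiener theorem [BDK], it is the trace of some $\phi\in C_c^\infty(\GG)$.

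Let $M^1$ be the common kernel of the characters $\omega$. By Fourier inversion in $\omega$, the restriction of the constant term $\phi^{(Q)}$ to $M\setminus M^1$ has trace zero in every irreducible $\varrho$. So its regular orbital integrals vanish [Kaz]. A regular semisimple element that lies in no compact subgroup belongs to $M\setminus M^1$, where $M$ is the centralizer of the split part of its torus. By descent, the orbital integral of $\phi$ at such an element is zero.

We may therefore multiply $\phi$ by the characteristic function of the union of the compact subgroups, which is open and closed, without changing its traces. The support is then covered by finitely many compact open subgroups.
\end{proof}

\subsection{Proof of Proposition 3.1}

Fix $K$, $\kappa$ and the $\phi_j$. Let $W$ be a representation of finite length with a non-degenerate invariant Hermitian form. Decompose it under $K_j$ as an orthogonal sum $W_j^+\oplus W_j^-$ of a positive and a negative part, and put
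$$\Lambda(W)=\sum_j\big(\tr(\phi_j|W_j^+)-\tr(\phi_j|W_j^-)\big).$$
This is independent of the decompositions. It equals $\pm\tr W(\phi)$ if the form is definite. An irreducible submodule $W_1$ is either non-degenerate or isotropic, and in the second case $\Lambda(W)=\Lambda(W_1^\perp/W_1)$. So $\Lambda(W)$ is a sum of values of $\Lambda$ on irreducible Hermitian subquotients of $W$.

Let $(\Sigma,h)$ be as in 3.1. Write $I_0$ as an $h_0$-orthogonal sum of irreducible tempered representations $\Sigma_l$, on which $h_0$ is definite of sign $\eta_l$. We have $\kappa(\Sigma_l)=\kappa(\Sigma)$. We claim that
$$\Lambda(\Sigma)=0\ \text{ if }\kappa(\Sigma)>\kappa,\qquad\Lambda(\Sigma)=\sum_l\eta_l\dim\Sigma_l^K\ \text{ if }\kappa(\Sigma)=\kappa.\eqno(1)$$
The right-hand sides are the values of $\Lambda(I_0,h_0)$. We argue by descending induction on $\kappa(\Sigma)$ within a Bernstein component.

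The restriction of $I_t$ to $K_j$ is independent of $t$. So $\Lambda(I_t,h_t)$ is locally constant outside the finitely many $t\in(0,1]$ at which $h_t$ degenerates. At such a point, the Jantzen filtration has layers $W^0,W^1,\dots$ carrying non-degenerate invariant forms, and $W^0$ is the Langlands quotient. The limits of $\Lambda(I_t,h_t)$ from the right and from the left are $\sum\Lambda(W^n)$ and $\sum(-1)^n\Lambda(W^n)$ ([V], \S3). By 3.2(1) and the induction hypothesis, $\Lambda(W^n)=0$ for $n\ge1$. Hence $\Lambda(\Sigma)=\Lambda(I_0,h_0)$, which proves (1).

Now let $h$ be positive definite. Take $\kappa=\kappa(\Sigma)$, and take $K$ so small that every $\Sigma_l^K$ is non-zero. By 3.2(1), $p_\kappa\Sigma=I_1$. Therefore
$$\sum_l\eta_l\dim\Sigma_l^K=\Lambda(\Sigma)=\tr\Sigma(\phi)=\dim I_1^K=\sum_l\dim\Sigma_l^K.$$
So every $\eta_l$ equals $1$. \hfill$\square$

\section{Proof of the theorem}

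We return to the notation of the introduction, and write each tempered linear factor of $\tau$ as a product of discrete series. This gives data as in 1.5, with core $(\sigma_0,\sigma'_0)$. We number the letters so that the point $b$ satisfies $b_1\ge\dots\ge b_k>0$. Let $w=(1,\dots,k)$. Let $u$ be obtained from $w$ by reversing each block of equal $b_i$ and then changing all signs. The families $I_s$ and $\tilde I_s$ are the restrictions of $\Pi_w$ and $\check\Pi_u$ to a subtorus, and $J(s)$ is the restriction of $J=J_{w|u}:\check\Pi_u\to\check\Pi_w$. The form $\cL_w$ is regular at imaginary points, so its restriction is the function $\cL(s)$ of the introduction. It therefore suffices to prove (i) with all $k$ variables independent.

If $m(\sigma_0,\sigma'_0)=0$, then 1.5(2) gives $\cP=0$ and $m(\sigma,\sigma')=0$, and there is nothing more to prove. We assume that $m(\sigma_0,\sigma'_0)=1$. By 2.1(1), this is precisely the condition that $E(\varphi,\varphi')=\mu(G,G')$ and that $(\sigma,\sigma')$ is the Gross--Prasad pair.

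\medskip
\emph{Assertions (i), (ii), (iii).} Let $\check\fa$, $\check\ff$ denote the divisors of 1.6 and 2.2 for the contragredient core. That core has the same parameters as the original one, up to conjugation by the full orthogonal groups. Put
$$L_1=\prod L(\hf,(\pi_i\oplus\check\pi_i)\otimes(\pi_j\oplus\check\pi_j)),$$
the product being over the unordered pairs of positive indices on opposite sides. By 1.6(1) and Proposition 1.6,
$$\dv\cL_w=\dv L_1-\sum_i\big(\fa(\pi_i)+\check\fa(\check\pi_i)\big).$$
The letters of $\check\Pi_u$ carry the representations $\pi_i$ with $i>0$. So Proposition 2.2 gives
$$\dv J=\sum_i\check\ff(\pi_i)-\dv\gamma(0,\fn_1).$$
Here $\fn_1$ is the sum, over the pairs $0<i<j$ on the same side, of the $\pi_i\otimes\pi_j$ and of those $\pi_i\otimes\check\pi_j$ for which $b_i>b_j$.

Let $\varphi_{(i)}$ be the parameter of the member of the core on the side of $i$, and $\varphi^{(i)}$ that of the other member. Put $\fn=\fn_1\oplus\bigoplus_i(\pi_i\otimes\varphi_{(i)}\oplus r(\pi_i))$. Adding the two divisors and applying Proposition 2.3, we find that the form $\cL_w(\cdot,J\,\cdot)$ on $C_w\times\check C_u$ has divisor
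$$\dv\Big(\frac{L_1\prod_i\gamma(\hf,\pi_i\otimes\varphi^{(i)})}{\gamma(0,\fn)}\Big)-\sum_i\big(\fa(\pi_i)+\check\fa(\pi_i)\big).\eqno(1)$$

The last sum is supported in the sets $\re s_i\le-\hf$, so it does not meet $b$. Write $\approx$ for equality up to a unit of the local ring at $b$. If $\theta$ is tempered and $\re x>0$, then $L(x,\theta)$ is finite and non-zero. Hence $\gamma(\hf,\pi_i\otimes\varphi^{(i)})\approx L(\hf,(\pi_i\oplus\check\pi_i)\otimes\varphi^{(i)})$, and the numerator in (1) is $\approx L(\hf,\varphi_s\otimes\varphi'_s)$. Moreover $\Ad\varphi_s\oplus\Ad\varphi'_s$ is the sum of $\fn$, of $\check\fn$, and of a representation that is tempered at $b$. All the exponents of $\fn$ at $b$ are positive. Thus
$$\gamma(0,\fn)\doteq L(1,\check\fn)/L(0,\fn)\approx L(1,\Ad\varphi_s)L(1,\Ad\varphi'_s).$$
We conclude that no component of the divisor of $\cP=\Omega\,\cL_w(\cdot,J\,\cdot)$ passes through $b$.

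The point $b$ is dominant for both $\Pi_w$ and $\check\Pi_u$. By 1.5(4), the localizations of $C_w$ and $\check C_u$ at $b$ are free, with bases $e_w$ and $\check e_u$. Let $\ell_s$ and $\tilde\ell_s$ be the corresponding coordinates. The rational function $U=\cP(e_w,\check e_u)$ has no zero or polar divisor through $b$. Since the local ring is factorial, $U$ is a unit there, and
$$\cP(s;f,\tilde f)=U(s)\,\ell_s(f)\,\tilde\ell_s(\tilde f).$$
The right-hand side is holomorphic at $b$. The forms $\ell_b$ and $\tilde\ell_b$ are bases of $\Hom_H(I_b,\xi)$ and $\Hom_H(\tilde I_b,\xi^{-1})$. This proves (i), (ii) and (iii).

\medskip
\emph{Assertion (iv).} If $m(\sigma,\sigma')=1$, then $\Hom_H(\Sigma,\xi)$ and $\Hom_H(\check\Sigma,\xi^{-1})$ are non-zero by 1.2. They embed in the lines spanned by $\ell_b$ and $\tilde\ell_b$. So both forms factor through the Langlands quotients, and so does $\cP_{\sigma,\sigma'}$. The converse is immediate.

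\medskip
\emph{Assertion (v).} We return to the variables of the introduction. Apply 3.1 to $\Sigma$ with its inner product and with $\lambda=b$. Put
$$\beta_t(f,f')=\Omega(tb)\,\cL(tb;f,h_t(\cdot,f')).$$
For $0<t\le1$, this equals $u(t)\cP(tb;f,a_t\bar f')$. The point $tb$ defines Langlands data with the same core, so by (i) and (iii) the form $\beta_t$ is holomorphic there and has rank one. At $t=0$, both $\Omega$ and $\cL$ are regular, and $\beta_0\ne0$ by 1.5(3). So $\beta_t$ is a continuous family of forms of rank one on $[0,1]$.

Since $\Sigma$ is Hermitian, the tempered linear factors of $\tau$ are self-dual. Hence $\Omega(\bar tb)=\overline{\Omega(tb)}$ and $\Omega(0)>0$. For small imaginary $t$, the form $\cL$ is given by the integral of 1.2. Replacing the variable of integration by its inverse gives $\beta_t(f,f')=\overline{\beta_{\bar t}(f',f)}$. By analytic continuation, $\beta_t$ is Hermitian for $t\in[0,1]$.

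A continuous family of Hermitian forms of rank one has constant sign. By Proposition 3.1, $h_0$ is positive definite, so $\beta_0\ge0$ by 1.4(2). Therefore $\cP_{\sigma,\sigma'}(f,\bar f)=\beta_1(f,f)\ge0$. \hfill$\square$

\section*{Bibliography}
\small
\setlength{\parindent}{0pt}\setlength{\parskip}{2pt}

[AGRS] A. Aizenbud, D. Gourevitch, S. Rallis, G. Schiffmann: \emph{Multiplicity one theorems}, Ann. of Math. 172 (2010).

[BM] D. Barbasch, A. Moy: \emph{A unitarity criterion for $p$-adic groups}, Invent. Math. 98 (1989).

[BDK] J. Bernstein, P. Deligne, D. Kazhdan: \emph{Trace Paley--Wiener theorem for reductive $p$-adic groups}, J. Analyse Math. 47 (1986).

[BZ] I. Bernstein, A. Zelevinsky: \emph{Induced representations of reductive $p$-adic groups I}, Ann. Sci. ENS 10 (1977).

[Bo] P. Boisseau: \emph{Residues of Rankin--Selberg Zeta integrals and the split non-tempered Gan--Gross--Prasad conjectures}, arXiv:2511.21798.

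[BW] A. Borel, N. Wallach: \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., AMS (2000).

[CF] L. Cai, Y. Fan: \emph{Families of canonical local periods on spherical varieties}, arXiv:2107.05921.

[CCW] R. Chen, J. Q. Chong, C. Wang: \emph{Non-tempered Gan--Gross--Prasad conjecture for classical groups: the Bessel case}, arXiv:2611.20494.

[C] D. Ciubotaru: \emph{Types and unitary representations of reductive $p$-adic groups}, Invent. Math. 213 (2018).

[GGP1] W. T. Gan, B. Gross, D. Prasad: \emph{Symplectic local root numbers, central critical $L$-values, and restriction problems in the representation theory of classical groups}, Ast\'erisque 346 (2012).

[GGP2] W. T. Gan, B. Gross, D. Prasad: \emph{Branching laws for classical groups: the non-tempered case}, Compos. Math. 156 (2020).

[H] J. Haan: \emph{The Bessel period of $U(3)$ and $U(2)$ involving a non-tempered representation}, arXiv:1403.5061.

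[II] A. Ichino, T. Ikeda: \emph{On the periods of automorphic forms on special orthogonal groups and the Gross--Prasad conjecture}, Geom. Funct. Anal. 19 (2010).

[JPSS] H. Jacquet, I. Piatetski-Shapiro, J. Shalika: \emph{Rankin--Selberg convolutions}, Amer. J. Math. 105 (1983).

[Kap] E. Kaplan: \emph{Complementary results on the Rankin--Selberg gamma factors of classical groups}, J. Number Theory 146 (2015).

[Kaz] D. Kazhdan: \emph{Cuspidal geometry of $p$-adic groups}, J. Analyse Math. 47 (1986).

[Li] Y. Liu: \emph{Refined global Gan--Gross--Prasad conjecture for Bessel periods}, J. Reine Angew. Math. 717 (2016).

[Lo] D. Loeffler: \emph{Gross--Prasad periods for reducible representations}, Forum Math. 33 (2021).

[M] C. Moeglin: \emph{Multiplicit\'e 1 dans les paquets d'Arthur aux places $p$-adiques}, Clay Math. Proc. 13 (2011).

[MR] C. Moeglin, D. Renard: \emph{Sur les paquets d'Arthur des groupes classiques et unitaires non quasi-d\'eploy\'es}, Lecture Notes in Math. 2221 (2018).

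[MVW] C. Moeglin, M.-F. Vign\'eras, J.-L. Waldspurger: \emph{Correspondances de Howe sur un corps $p$-adique}, Lecture Notes in Math. 1291 (1987).

[MW] C. Moeglin, J.-L. Waldspurger: \emph{La conjecture locale de Gross-Prasad pour les groupes sp\'eciaux orthogonaux: le cas g\'en\'eral}, Ast\'erisque 347 (2012). Numbering follows the version of 31 December 2009.

[Mor] K. Morimoto: \emph{On Ichino--Ikeda type formula of Whittaker periods for unitary groups}, arXiv:2403.19166.

[Q] Y. Qiu: \emph{The Bessel period functional on $SO(5)$: the nontempered case}, arXiv:1312.5793.

[R] D. Renard: \emph{Repr\'esentations des groupes r\'eductifs $p$-adiques}, Cours Sp\'ecialis\'es 17, SMF (2010).

[S] F. Shahidi: \emph{Fourier transforms of intertwining operators and Plancherel measures for $GL(n)$}, Amer. J. Math. 106 (1984).

[V] D. Vogan: \emph{Unitarizability of certain series of representations}, Ann. of Math. 120 (1984).

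[W1] J.-L. Waldspurger: \emph{La conjecture locale de Gross-Prasad pour les repr\'esentations temp\'er\'ees des groupes sp\'eciaux orthogonaux}, Ast\'erisque 347 (2012).

[W2] J.-L. Waldspurger: \emph{Une formule int\'egrale reli\'ee \`a la conjecture locale de Gross-Prasad, 2e partie}, Ast\'erisque 346 (2012).

[W3] J.-L. Waldspurger: \emph{La formule de Plancherel pour les groupes $p$-adiques, d'apr\`es Harish-Chandra}, J. Inst. Math. Jussieu 2 (2003).

[W4] J.-L. Waldspurger: \emph{Une variante d'un r\'esultat de Aizenbud, Gourevitch, Rallis et Schiffmann}, Ast\'erisque 346 (2012).

[X] B. Xu: \emph{On the cuspidal support of discrete series for $p$-adic quasisplit $Sp(N)$ and $SO(N)$}, Manuscripta Math. 154 (2017).

[Z] A. Zelevinsky: \emph{Induced representations of reductive $p$-adic groups II}, Ann. Sci. ENS 13 (1980).

\end{document}
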